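# The complexity of the star height problem

Claude

*Autonomous unpublished manuscript*

## Abstract

The star height of a regular language is the least nesting depth of Kleene stars in a regular expression for it. Computing it is one of the oldest problems of automata theory.

Hashiguchi showed in 1988 that this is possible, and in 2005 Kirsten gave an algorithm that runs in doubly exponential space. The problem was known to be PSPACE-hard, and its exact complexity was left open.

We close this gap. The problem is 2EXPSPACE-complete for regular expressions and non-deterministic automata, and EXPSPACE-complete for deterministic automata. Hardness holds already for height one. We also show that rewriting an expression to minimal height costs a triply exponential blow-up in the worst case, and never more. Our methods come from the work of Mandel, Mascle and Zetzsche on indexed languages: summaries of words for the size bound, and counters checked by alternation for the lower bounds.

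## 1 Introduction

**Star height.** The star is the only operator that lets a regular expression denote an infinite language, so its nesting depth is a natural measure of complexity. Eggan [4] introduced this measure in 1963, showed that it is unbounded, and asked how to compute it. Dejean and Schützenberger [3] showed that it is unbounded even over two letters.

**Deciding star height.** The *star height problem* asks whether a given regular language has star height at most $h$. McNaughton [15] solved it for group languages. Hashiguchi solved it for $h=1$ in 1982 [7] and in general in 1988 [8].

The first complexity bound is due to Kirsten [11]. He reduced the problem to limitedness of automata with nested counters and obtained doubly exponential space for non-deterministic automata (NFAs). Colcombet and Löding [2] extended the approach to trees, and Bojańczyk [1] gave a short proof based on games.

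Lower bounds have stayed far behind. The best ones we know of are PSPACE-hardness for NFAs [9, 11] and NP-hardness for deterministic automata (DFAs) [6].

**Contribution.** We show that Kirsten's bound is optimal. For every fixed $h\ge1$, the problem is 2EXPSPACE-complete for expressions and NFAs, and EXPSPACE-complete for DFAs. We also determine how large an expression of minimal height can be forced to be: triply exponential in a given expression or NFA, and doubly exponential in a given DFA.

**Why is this surprising?** Related questions, such as star-freeness, are PSPACE-complete for NFAs. Kirsten's algorithm stacks three subset constructions, and one might expect some of them to be redundant. We show that they reflect three alternating quantifiers, all present at height one. An adversary chooses a word. The expression then chooses what to forget about that word. Finally, the adversary changes what was forgotten.

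**Main ingredients.** We take two ideas from Mandel, Mascle and Zetzsche [14].

The first is to compress a word into a *summary*, which drops the middle of a sequence of factors that evaluate to the same idempotent. This builds on work of Gimbert, Mascle and Totzke [5]. By results of Jecker [10], summaries over Boolean matrices have singly exponential size. We show that an automaton can skip the dropped parts without incrementing its counter, which bounds the size of optimal expressions. In the lower bound we use the same loss of information against the expression: a star that absorbs a suitable long word must forget one of two residues.

The second idea is to measure a long distance by many two-state automata, one per bit of a counter, and to run them through alternation. We use their counter with exponentially many bits.

The lower bounds are the main new results. The upper bounds for the decision problems are Kirsten's, and we recover them along the way.

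**Outline.** Sections 2 and 3 contain the notation and the results. Section 4 expresses star height through costs of runs. Sections 5 to 7 bound these costs using summaries. Section 8 proves the lower bounds and can be read on its own. Routine proofs are in the appendix.

## 2 Preliminaries

**Expressions.** Expressions are built from $\emptyset$, $\varepsilon$ and letters by union, concatenation and star. The *size* of an expression is its number of nodes, and its *height* is its nesting depth of stars. We write $\mathrm{sh}(L)$ for the least height of an expression for $L$. By state elimination, an automaton with $n$ states accepts a language of star height at most $n$.

**Monoids.** In a finite monoid, write $x\le_{\mathcal J}y$ if $x=uyv$ for some $u,v$. The *depth* of $x$ is the largest $j$ for which there are idempotents $e_1>_{\mathcal J}\dots>_{\mathcal J}e_j\ge_{\mathcal J}x$. Every element has depth at least 1, and a product is at least as deep as each factor.

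It is standard that distinct idempotents $e,f$ with $f=efe$ satisfy $f<_{\mathcal J}e$. Hence

$$e\neq f\text{ idempotent and } f=efe\quad\Longrightarrow\quad \mathrm{depth}(f)>\mathrm{depth}(e).\tag{1}$$

**Theorem 2.1 (Jecker [10, Theorems 1 and 2]).** *Let $\mathbb B$ be the monoid of Boolean $\nu\times\nu$ matrices. Put $\lambda=(\nu^2+\nu+2)/2$ and $\rho=(2|\mathbb B|^4)^\lambda$. Every element of $\mathbb B$ has depth at most $\lambda$. Every word of length $\rho$ over $\mathbb B$ has two adjacent non-empty factors whose products are the same idempotent.*

**Complexity.** We write $\exp_2(n)=2^{2^n}$ and $\exp_3(n)=2^{\exp_2(n)}$. Hardness refers to polynomial-time many-one reductions.

## 3 Main results

**Deciding star height.** Height zero just means finiteness. Every other height is as hard as the general problem.

**Theorem 3.1.** *Deciding whether $\mathrm{sh}(L)\le h$ is 2EXPSPACE-complete if $L$ is given by an expression or an NFA. It is EXPSPACE-complete if $L$ is given by a DFA. This holds when $h$ is part of the input, and also for every fixed $h\geq1$.*

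For $h=1$, an alphabet of five letters suffices.

**Expressions of minimal height.** The next two results give matching bounds on their size.

**Theorem 3.2.** *From an expression or NFA (resp. a DFA), one can compute an equivalent expression of minimal height in triply (resp. doubly) exponential time.*

**Theorem 3.3.** *For all large $n$, there is a language of star height one that has an expression of size polynomial in $n$, but no height-one expression of size below $\exp_3(n)$. The same holds for polynomial-size DFAs, with $\exp_2(n)$ in place of $\exp_3(n)$.*

## 4 Costs of runs

**Priority automata.** A *priority automaton* is an NFA with $\varepsilon$-transitions in which each transition has a priority in $\{0,\dots,K\}$. A *stretch* of a run is a sequence of consecutive transitions.

A run has *cost* at most $D$ if, for every odd $o$, every stretch with no priority above $o$ contains at most $D$ transitions of priority $o$. The cost of a concatenation of runs is at most the sum of their costs. The automaton is *limited by $D$* if every accepted word has an accepting run of cost at most $D$.

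**The automaton for height $h$.** The following is a variant of Kirsten's construction [11]. Let $\mathcal D$ be a complete DFA for $L\subseteq\Sigma^*$, with $n$ states, initial state $q_0$ and final states $F$. Let $h\le n$.

The states of $\mathcal A_h$ are tuples $(P_1,\dots,P_j;R)$ of sets of states of $\mathcal D$, where $0\le j\le h$ is the *level*. Intuitively, $P_1,\dots,P_j$ are invariants of the stars that are currently open. Put $o_j=2(h-j)+1$. The transitions from a state of level $j$ are as follows.

| name | transition | condition | priority |
|---|---|---|---|
| read $a$ | $(\bar P;R)\to(\bar P;R\cdot a)$ | none | $o_j$ |
| open | $(\bar P;R)\to(\bar P,P;P)$ | $R\subseteq P$ and $j<h$ | $o_j$ |
| repeat | $(\bar P,P;R)\to(\bar P,P;P)$ | $R\subseteq P$ | $o_j+1$ |
| close | $(\bar P,P;R)\to(\bar P;P)$ | $R\subseteq P$ | $o_{j-1}$ |

The last three read no input. The initial state is $(\,;\{q_0\})$, and the final states are the $(\,;R)$ with $R\subseteq F$.

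The last component always contains the current state of $\mathcal D$, so $\mathcal A_h$ accepts only words of $L$. It accepts all of them by staying on level 0.

**Lemma 4.1.** *If $\mathrm{sh}(L)\le h$, then $\mathcal A_h$ is limited by some number. If $\mathcal A_h$ is limited by $d\ge2$, then $L$ has an expression of height at most $h$ and size $|\Sigma|\cdot d^{O(n^2)}$, computable in time polynomial in this bound.*

The proof is in Appendix A. It remains to bound $d$, which we do through the following statement.

**Proposition 4.2.** *Let $\mathcal A$ be a priority automaton with state set $S$, and let $\nu=|S|(K+1)$. There is a number $d=2^{O(\nu^8)}$, given explicitly in terms of $\nu$, with the following property. For every non-empty word $u$ and every $D$, there is a word $u'$ such that for all states $p,q$: if $u'$ has a run from $p$ to $q$ of cost at most $D$, then $u$ has a run from $p$ to $q$ of cost at most $d$.*

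Exponential bounds on the limit are classical for distance automata [13]. For nested counters, the finite-memory strategies of [1] offer another route to them. Our proof uses summaries.

## 5 The run monoid

**Types.** Fix $\mathcal A$ as in Proposition 4.2. The *type* of a non-empty run from $p$ to $q$ is $(p,k,q)$, where $k$ is its largest priority. Let $M$ be the monoid of sets of such triples, with product

$$xy=\{(p,\max(k,k'),r)\mid (p,k,q)\in x,\ (q,k',r)\in y\}.$$

Map $x$ to the relation $\{((p,i),(q,\max(i,k)))\mid (p,k,q)\in x,\ 0\le i\le K\}$. This is an injective morphism into the monoid $\mathbb B$ of Theorem 2.1. We regard $M$ as a submonoid of $\mathbb B$, and we always measure depth in $\mathbb B$.

**Stabilisation.** For an idempotent $e\in M$, put

$$e^\circ=\{(r,k,r)\in e\mid k\text{ even}\},\qquad e^\sharp=e\,e^\circ e.$$

This operation follows Leung [12] and Kirsten [11]. We call $e$ *stable* if $e^\sharp=e$.

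Clearly $e^\sharp\subseteq e$ and $e^\sharp=ee^\sharp e$. Moreover, $e^\sharp$ is idempotent. Indeed, $e^\sharp e^\sharp=ee^\circ ee^\circ e$ is contained in $e^\sharp e=e^\sharp$, and it contains $ee^\circ e^\circ e^\circ e\supseteq e^\sharp$. So by (1), $\mathrm{depth}(e^\sharp)>\mathrm{depth}(e)$ whenever $e$ is unstable.

**Profiles.** An element $x\in M$ is a *$B$-profile* of a non-empty word $u$ if the following hold.

- **(P1)** Every triple in $x$ is the type of a run on $u$ of cost at most $B$.
- **(P2)** For every $D$ there is a non-empty word $u'$ such that every run on $u'$ of cost at most $D$ has its type in $x$.

Proposition 4.2 follows once every non-empty word has a $d$-profile.

**Lemma 5.1.** *Every letter has a $2\nu$-profile. If $x$ is a $B$-profile of $u$ and $y$ is a $B'$-profile of $v$, then $xy$ is a $(B+B')$-profile of $uv$.*

*Proof.* For a letter, take the set of types of all runs on it. A shortest run of a given type never repeats a combination of state, largest priority so far, and whether the letter has been read. So it has fewer than $2\nu$ transitions.

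For a product, concatenate runs to get (P1). Use the word $u'v'$ for (P2). ∎

## 6 Summarizing words

A *summary* of a non-empty word $v$ over $\mathbb B$ is defined inductively.

- If $v$ is a letter, it is a summary of itself, of size 1.
- If $v=v_1v_2$, a summary of $v_1$ followed by a summary of $v_2$ is a summary of $v$.
- Suppose $v=v_1v_2v_3$, where the three factors are non-empty and have the same idempotent product $e$. Then a summary of $v_1$, a marker $e^+$ and a summary of $v_3$ form a summary of $v$.

In the last two cases, the size is the sum of the two sizes. The next lemma follows the three stages of [14, Section 7], which go back to [5].

**Lemma 6.1.** *Every non-empty word over $\mathbb B$ has a summary of size at most $Z=(3|\mathbb B|\rho^2)^\lambda$.*

*Proof.* The depth of a word is the depth of its product. Put $Z_j=(3|\mathbb B|\rho^2)^j$. We show by induction that words of depth $j$ have summaries of size less than $Z_j$. Let $v$ have depth $j$. All its factors have depth at most $j$.

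*Stage I: Atoms.* Repeatedly cut off the shortest non-empty prefix of depth $j$, and call these prefixes *atoms*. An atom without its last letter is empty or has smaller depth. So each atom has a summary of size at most $Z_{j-1}$. The remainder contributes less than $Z_{j-1}$.

*Stage II: Blocks.* Group the atoms into *blocks* of $\rho$ atoms, leaving fewer than $\rho$ over. By Theorem 2.1, block $i$ contains adjacent factors $f_i,g_i$, made of whole atoms, with the same idempotent product $e_i$. This idempotent has depth $j$.

Call blocks $i<i'$ *linked* if $e_i=e_{i'}$ and the factor from the start of $g_i$ to the end of $f_{i'}$ also has product $e_i$. We claim that a set of pairwise unlinked blocks has at most $|\mathbb B|\rho$ members.

Otherwise it contains blocks $i_0<\dots<i_\rho$ with the same idempotent $e$. Let $y_t$ be the product from the start of $g_{i_{t-1}}$ to the end of $f_{i_t}$. These factors are adjacent, and $y_t=ey_te$. By Theorem 2.1, some product $y_s\cdots y_t$ is idempotent. Its depth is at most $j$, so it equals $e$ by (1). Then $i_{s-1}$ and $i_t$ are linked, a contradiction.

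*Stage III: Merging.* Start at the first block $i$. Let $i'$ be the last later block linked to it, or $i'=i$ if there is none. Summarize the blocks from $i$ to $i'$, replacing everything between $f_i$ and $g_{i'}$ by $e_i^+$ if $i<i'$. This keeps at most $2\rho$ atoms. Continue with block $i'+1$.

The starting blocks are pairwise unlinked. So the total size is less than $(2|\mathbb B|\rho^2+\rho)Z_{j-1}\le Z_j$. ∎

## 7 Pumping and skipping

**Pumping.** By repeating an idempotent often, we force every cheap run through a loop whose largest priority is even.

**Lemma 7.1.** *If an idempotent $e$ is a $B$-profile of $u$, then so is $e^\sharp$.*

*Proof.* (P1) holds because $e^\sharp\subseteq e$. For (P2), fix $D$ and take the word $u'$ given for $e$. Consider a run of cost at most $D$ on $(u')^N$, and split it into $N$ runs on $u'$. Some state $r$ occurs at $(N-1)/|S|$ or more of the interior split points. Its consecutive occurrences delimit loops with types in $e$.

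Suppose the largest priority of each loop is odd, and list these priorities. An interval of this list with maximum $o$ contains $o$ at most $D$ times. By induction on the maximum, the list has fewer than $(D+1)^{K+1}$ entries.

So for $N$ large in terms of $D$ and $\mathcal A$, some loop has its type in $e^\circ$. The parts before and after this loop have types in $e$. Hence the whole run has its type in $e^\sharp$. ∎

**Skipping.** If all idempotents are stable, a run can cross the dropped parts of a summary on such loops.

**Lemma 7.2.** *Let $x_i$ be a $B$-profile of $u_i$, for $1\le i\le t$. If no product $x_i\cdots x_j$ is an unstable idempotent, then $x_1\cdots x_t$ is a $(Z+2)B$-profile of $u_1\cdots u_t$.*

*Proof.* (P2) holds by Lemma 5.1. For (P1), define a *path* through an interval $x_i,\dots,x_j$ to be a choice of one triple from each element, with matching states. It *realizes* the product of these triples.

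*Claim.* Let $(p,k,q)\in x_i\cdots x_j$, and let $o\ge k$ be odd. If the interval has a summary of size $s$, then some path realizes $(p,k,q)$ using at most $s$ triples of priority $o$.

We use induction on the summary. The first two cases are immediate. In the third case, $e$ is stable. So $(p,k,q)$ is the product of triples $(p,k_1,r)$, $(r,k_2,r)$, $(r,k_3,q)$ of $e$ with $k_2$ even. Since $k_2\le o$ and $o$ is odd, we have $k_2<o$. Thus any path through $v_2$ that realizes $(r,k_2,r)$ avoids priority $o$. Apply the induction hypothesis to $v_1$ and $v_3$. This proves the claim.

Now fix a triple in $x_1\cdots x_t$. For each path realizing it, count the triples of priority $K,K-1,\dots,0$. Choose a path whose vector of counts is lexicographically least.

An interval of this path with odd maximum $o$ has at most $Z$ triples of priority $o$. Otherwise, the claim and Lemma 6.1 give a replacement that realizes the same triple and decreases the vector.

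Replace each triple of the path by a run from (P1). Consider a stretch with no priority above $o$. It contains an interval of these runs entirely, and at most $Z$ of those use priority $o$. It meets at most two further runs. Each run contributes at most $B$ transitions of priority $o$. ∎

**Proof of Proposition 4.2.** Put $C=3Z+7$. We prove the following by descending induction on $j\le\lambda$: if $u_1,\dots,u_t$ have $B$-profiles of depth at least $j$, then their concatenation has a $C^{\lambda-j+1}B$-profile.

From the sequence of profiles, repeatedly cut off the shortest prefix that contains an interval whose product is an unstable idempotent. Call these prefixes *segments*. The remainder, if non-empty, yields a $(Z+2)B$-profile by Lemma 7.2.

In a segment, the interval in question is a suffix, say with product $e$. Lemma 7.2 applies to the part before this suffix, and to the suffix without its last element, whenever they are non-empty. By Lemmas 5.1 and 7.1, the word of the segment has a $(2Z+5)B$-profile of the form $xe^\sharp$.

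This profile has depth greater than $j$. So there are no segments if $j=\lambda$, and otherwise the induction hypothesis applies to them. By Lemma 5.1, the whole word has a profile with bound

$$C^{\lambda-j}(2Z+5)B+(Z+2)B\le C^{\lambda-j+1}B.$$

Start from single letters, with $j=1$. This gives $d=2\nu C^\lambda=2^{O(\nu^8)}$. ∎

**Building the expression.** Apply Proposition 4.2 to the disjoint union of $\mathcal A_h$ and $\mathcal D$, giving priority 0 to the transitions of $\mathcal D$. Here $\nu=2^{O(n^2)}$.

Suppose $\mathcal A_h$ is limited by $D$, and let $u\in L$ be non-empty. The run of $\mathcal D$ on $u'$ has cost 0, so $u$ and $u'$ lead from $q_0$ to the same state. Thus $u'\in L$, and $u'$ has an accepting run in $\mathcal A_h$ of cost at most $D$. Hence $u$ has one of cost at most $d$. The empty word, if it lies in $L$, has a run of cost 0. With Lemma 4.1, we obtain

$$\mathrm{sh}(L)\le h\iff \mathcal A_h\text{ is limited by }d,\qquad\text{where } d=\exp_2(O(n^2)).\tag{2}$$

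This condition can be tested in exponential space (Appendix A). For the least $h$ that passes, Lemma 4.1 gives an expression of doubly exponential size. NFAs and expressions are determinized first. This proves Theorem 3.2 and the upper bounds in Theorem 3.1.

## 8 Lower bounds

**Overview.** We reduce from a question of the form $\exists x\,\forall y\,\exists z$ about bit sequences. Such questions are familiar from quantified temporal logic [16].

The words of our language consist of cells. Each cell carries one bit of $x$ and a word with two residues. An expression of height one can keep track of either residue, but not of both. The residue it gives up is a bit of $y$. By pumping, we can then assign any value to that residue, which gives a bit of $z$.

### Step I: A problem with three quantifiers

A *system* consists of a number $\ell\ge2$ and three formulas $\mathit{Init}$, $\mathit{Step}$, $\mathit{Fin}$ in conjunctive normal form. A *track* of length $T\ge1$ is an element of $(\{0,1\}^\ell)^T$.

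Tracks $x,y,z$ of equal length define vectors $v_t=(x_t,y_t,z_t)$. The triple $(x,y,z)$ is *legal* if $\mathit{Init}(v_1)$ holds and $\mathit{Step}(v_t,v_{t+1})$ holds for all $t<T$. It is *successful* if $\mathit{Fin}(v_T)$ holds as well.

A track $x$ is *viable* if for every $y$ some $z$ makes the triple legal. It is *winning* if for every $y$ some $z$ makes the triple successful. The system is *bounded* if only finitely many tracks are viable.

**Lemma 8.1.** *Fix a deterministic one-tape Turing machine. Suppose that on an input $w$ of length $k\geq 1$, it halts and stays within cells $1,\dots,J$, where $J=2^m-1\ge k$. Then there is a bounded system that has a winning track if and only if $w$ is accepted. It can be constructed*

*(a) in time polynomial in $k+\log m$, or*

*(b) in time polynomial in $k+m$, with $\ell=O(\log(k+m))$.*

*Proof.* *The computation.* Let $\Gamma$ be the alphabet of tape symbols, optionally paired with a state, and let $\square$ be the empty tape symbol. For $0\le i\le J+1$, let $c_{t(J+2)+i}$ be the content of cell $i$ at time $t$. Put $c_p=\square$ for $p\le0$.

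Cells $0$ and $J+1$ always contain $\square$. So the local rule $f\colon\Gamma^3\to\Gamma$ of the machine gives

$$c_p=f(c_{p-J-3},c_{p-J-2},c_{p-J-1})\qquad(p>k).\tag{3}$$

Let $c=c_1\cdots c_T$ end at the first symbol that contains a halting state.

*The counter.* We use the automata $\mathcal C_1,\dots,\mathcal C_m$ of [14, Section 9]. They have alphabet $\{1,\dots,m\}$ and states $0,1$, and they start in $0$. On the letter $i$, the automaton $\mathcal C_j$ behaves as follows:

- if $i<j$, it keeps its state;
- if $i=j$, it must move from 0 to 1;
- if $i>j$, it must move from 1 to 0.

Together they increment an $m$-bit counter. So the words that all of them can read are the prefixes of a single word of length $J$. They all end in state 1 exactly on that word.

*Accusations.* Fix surjections, computed by small circuits, that let us read $x_t$ as a symbol of $\Gamma$ and $y_t$ as a symbol of $\{0,\dots,m\}\cup\{!_0,\dots,!_{70}\}$. Put $x_t=\square$ for $t\le0$. An *accusation* is a prefix $y_1\cdots y_p=0^q\,\pi\,!_i$ such that

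$$\pi\in\{1,\dots,m\}^*,\quad p>k,\quad i\equiv p\pmod{71},\quad x_p\ne f(x_{q-2},x_{q-1},x_q).$$

The index $i$ is needed only for Theorem 3.3. At most one prefix of $y$ is an accusation. It *passes test $j$* if $\mathcal C_j$ can read $\pi$ and, unless $q=0$, ends in state 1.

If an accusation passes all tests, then either $q=p-J-1$, or $q=0$ and $p\le J+1$. In both cases $x$ violates (3) at $p$. Conversely, any violation at a position $p>k$ has an accusation that passes all tests, with $q=\max(0,p-J-1)$.

*The testers.* For $1\le j\le m$, let $\mathcal T_j$ be a deterministic automaton that reads $(x,y)$. It blocks at position $p$ in exactly three cases:

- $p\le k$ and $x_p\ne c_p$;
- $x_{p-1}$ contains a halting state;
- $y_1\cdots y_p$ is an accusation that passes test $j$.

It accepts if it has not blocked and the last symbol of $x$ contains the accepting state.

The tester stores $j$, the position capped at $k+1$, and a bounded amount of further data. So its state has $O(\log(k+m))$ bits. Its transitions are computed by a circuit of size polynomial in $k+\log m$.

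If $x$ spells a prefix of $c$, then for every $y$ some tester does not block. Otherwise, consider the first position where $x$ departs from $c$. For a suitable $y$, one of the three cases blocks every tester there.

*The system.* Let $z_t$ hold the state of a tester after position $t$. The formula $\mathit{Init}$ describes the first transition of some $\mathcal T_j$, the formula $\mathit{Step}$ describes the later transitions, and $\mathit{Fin}$ describes acceptance.

Then $x$ is viable exactly when it spells a prefix of $c$. It is winning exactly when it spells $c$ and the machine accepts.

For (a), store the gate values of the circuits in further bits of $z_t$, which gives polynomially many clauses. For (b), use the conjunctive normal forms given by the truth tables. ∎

### Step II: Two residues that one star cannot keep

Let $\Delta=\{a,b\}$ and $X=\{a,ba,bb\}$. Every $u\in\Delta^*$ factors uniquely into words of $X$, possibly followed by one $b$. The *phase* of $u$ records whether this final $b$ is present. The *value* of $u$ is

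$$\mathrm{val}(u)=(|u|\bmod 5,\ \ \text{number of factors from }X\bmod 7)\in\mathbb Z_5\times\mathbb Z_7 .$$

When a word is appended, the new phase and the change of value depend only on that word and the old phase.

Number the two coordinates 0 and 1. Let $V_i(r)$ be the set of words whose coordinate $i$ equals $r$. These languages have height one:

$$V_0(r)=(\Delta^5)^*\Delta^r,\qquad V_1(r)=(X^7)^*X^r(\varepsilon+b).$$

*Axis $i$* is the subgroup on which coordinate $1-i$ vanishes. Since 5 and 7 are distinct primes, every non-trivial subgroup contains an axis.

**Chains and cuts.** A *chain* is a product $F_1\cdots F_t$ in which each factor is a letter or a star $Y^*$ with $Y$ finite. By distributivity, an expression of height at most one and size $s$ denotes a finite union of chains with at most $s$ factors each.

For a word in a chain, fix a factorization into letters and words from the sets $Y$. The *cuts* of a star are the endpoints of its $Y$-words. The factor between two cuts of the same star can be repeated or deleted without leaving the chain.

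**The hard word.** The word $\sigma=a^4b^6$ lies in $X^*$ and has value $(0,0)$. The letter $a$ has value $(1,1)$, which generates the group. Define

$$W_N=\big((\sigma^Na)^{35}\big)^N .$$

Its value is $(0,0)$. Like the unfoldings of [14], it offers a loop in every context that may be needed. Nested powers of this kind go back to [3, 15].

**Lemma 8.2.** *Let $N$ exceed the number of factors of a chain and the lengths of all words under its stars. Consider an occurrence of $W_N$ in a factorized word of this chain. It contains two cuts of the same star such that the corresponding prefixes of $W_N$ have the same phase and different values.*

*Proof.* One of the $N$ periods $(\sigma^Na)^{35}$ lies within a single factor of the chain, and this factor must be a star. Each of the 35 copies of $\sigma^N$ in that period contains a cut of the star.

Suppose that among the cuts in this period, the phase determines the value. Let $\tau$ range over the ten proper prefixes of $\sigma$. For $0\le g<35$, every position in copy $g$ has, for some $\tau$, the phase of $\tau$ and the value $g\cdot(1,1)+\mathrm{val}(\tau)$.

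For each $\tau$, at most one $g$ makes this the value of a cut with that phase. So at most ten copies contain a cut, a contradiction. ∎

### Step III: Constructing the language

Fix a system, and let $\Sigma=\{a,b,0,1,\#\}$. A *cell* is a word $u\xi$ with $u\in\Delta^*$ and a *digit* $\xi\in\{0,1\}$. A *row* consists of $\ell$ cells followed by $\#$. A *table* is a non-empty sequence of rows. We order its cells cyclically, so that the first cell is the successor of the last.

A cell $u\xi$ is *blank* if $\mathrm{val}(u)=(0,0)$. A *reading* of a non-blank cell is a choice of a coordinate $i$ whose residue $r$ is non-zero. The reading has

- *axis* $i$,
- *data bit* $r\bmod2$, and
- *colour* $\lfloor r/2\rfloor\bmod2$.

Here $r$ is taken in $\{1,\dots,4\}$ or $\{1,\dots,6\}$. On each axis, all four pairs of data bit and colour occur.

A reading of a table without blank cells chooses a reading of each cell. Its digits, axes and data bits form tracks $x$, $y$ and $z$. It has a *hit* if the colour of some cell equals the axis of that cell's successor.

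**Definition 8.3.** The language $L$ consists of

1. all words that are not tables,
2. all tables with a blank cell, and
3. all other tables with a reading that has a hit or is not successful.

Hits will let us cover the tables that mix blank and non-blank cells. They do not help when all cells are blank, because colours are then chosen after axes.

**Lemma 8.4.** *One can compute in polynomial time an expression for $L$, and a height-one expression for a language $L_1\subseteq L$ that contains all words of kinds 1 and 3. Moreover, $L$ has a DFA with $2^{O(\ell)}$ states, computable in time polynomial in $2^\ell$ and the size of the system.*

*Proof.* Put $G=\Delta^*(0+1)$. The expressions $U=\varepsilon+\Sigma^*\#$ and $U'=\varepsilon+\Sigma^*(0+1+\#)$ move to the start of a row and of a cell, respectively. The non-tables are

$$\varepsilon+\Sigma^*(a+b+0+1)+\Sigma^*\Delta\#\Sigma^*+\sum_{i<\ell}UG^i\#\Sigma^*+\Sigma^*G^{\ell+1}\Sigma^*.$$

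For sets of cells $H,H'$, define

$$\mathrm{Adj}(H,H')=U'H(\varepsilon+\#)H'\Sigma^*+H'U'H\#.$$

A table matches this expression exactly when some cell in $H$ has its successor in $H'$. Let $H_\gamma$ be the set of cells with a reading of colour $\gamma$, and let $A_\gamma$ be the set of cells with a reading of axis $\gamma$. Both are unions of sets $V_i(r)\xi$. Hits are described by $\mathrm{Adj}(H_0,A_0)+\mathrm{Adj}(H_1,A_1)$.

Now take a clause of $\mathit{Step}$. For $1\le j\le2\ell$, let $G_j$ be the set of cells with a reading that, together with the digit, falsifies all literals of the clause about cell $j$. This is again a union of sets $V_i(r)\xi$. Violations of the clause are described by

$$UG_1\cdots G_\ell\#G_{\ell+1}\cdots G_{2\ell}\#\Sigma^*.$$

Clauses of $\mathit{Init}$ and $\mathit{Fin}$ are treated in the same way, at the first and last row.

Let $L_1$ be the union of all these expressions. It contains all words of kinds 1 and 3, and every table in it is of kind 2 or 3. To obtain $L$, add the fixed regular language $U'(V_0(0)\cap V_1(0))(0+1)\Sigma^*$.

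A DFA can check all these conditions. It stores its position in the row, the current phase and value, the values and digits of the first cell and of the last $2\ell$ cells, and a few flags. ∎

**Lemma 8.5.** *If the system is bounded and has no winning track, then $\mathrm{sh}(L)\le1$.*

*Proof.* By Lemma 8.4, it suffices to cover the tables of kind 2 by finitely many height-one subsets of $L$. Put $K_i=V_{1-i}(0)$. The set $K_i(0+1)$ contains every blank cell. Each of its other cells has exactly one reading, with axis $i$.

*Tables with blank and non-blank cells.* Here some non-blank cell has a blank successor. So the table lies in $\mathrm{Adj}(H_\gamma,K_\gamma(0+1))$ for some $\gamma$. Every word of this language is a non-table, or has a blank cell, or has a reading with a hit. Hence the language is contained in $L$.

*Tables with only blank cells.* For tracks $x,y$, let $\mathrm{Box}(x,y)$ be the set of tables in which each cell lies in $K_i\xi$, where $\xi$ and $i$ are the corresponding bits of $x$ and $y$. This language has height one, and it contains all blank tables with digits $x$.

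Choose $T_0$ so that no track of length $T_0$ is viable.

- For each $x$ shorter than $T_0$, pick $y$ such that no triple $(x,y,z)$ is successful. Then $\mathrm{Box}(x,y)\subseteq L$.
- For each $x$ of length $T_0$, pick $y$ such that no triple $(x,y,z)$ is legal. Then $\mathrm{Box}(x,y)\Sigma^*\subseteq L$.

These finitely many languages cover all blank tables. ∎

For the converse, consider a factorized table in a chain. Call a cell $u\xi$ *free along axis $i$* if it is blank and $u$ contains two cuts of one star with the following property: they have the same phase, and the difference of their values generates a subgroup containing axis $i$.

**Lemma 8.6.** *Suppose a chain contained in $L$ contains a table with digits $x$ whose cells are all free, along axes $y$. Then no triple $(x,y,z)$ is successful.*

*Proof.* Repeating the factor between the two cuts of a free cell gives that cell any value on its axis. We can do this in all cells independently without leaving the chain.

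Suppose $(x,y,z)$ is successful. Give each cell a non-zero value on its axis, with the data bit prescribed by $z$ and with a colour different from the axis of its successor. The resulting table has no blank cell. Its only reading is successful and has no hit. So the table is not in $L$, a contradiction. ∎

### Computational hardness

Suppose $x$ is winning and $\mathrm{sh}(L)\le1$. Write $L$ as a finite union of chains, and take $N$ large enough for Lemma 8.2 in all of them.

The table with digits $x$ and with $W_N$ in every cell is blank, so it lies in one of the chains. By Lemma 8.2, each of its cells is free along some axis. Since $x$ is winning, this contradicts Lemma 8.6. Together with Lemma 8.5, we get for every bounded system

$$\mathrm{sh}(L)\le1\iff\text{there is no winning track}.$$

For a language in 2EXPSPACE, apply Lemma 8.1(a) with $m$ exponential in $k$, and construct the expression for $L$. For a language in EXPSPACE, apply Lemma 8.1(b) with $m$ polynomial in $k$. Then $\ell=O(\log k)$, so the DFA for $L$ has polynomial size. Both classes are closed under complement. This proves hardness for $h=1$.

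For larger fixed $h$, apply the following lemma $h-1$ times. Each application increases the size of an expression or DFA by a constant factor. The proof is in Appendix B.

**Lemma 8.7.** *If $L\neq\emptyset$ is regular and $\mathtt l,\mathtt r$ are new letters, then $\mathrm{sh}((\mathtt lL\mathtt rL)^*)=\mathrm{sh}(L)+1$.*

This completes the proof of Theorem 3.1.

### Expression size

We now prove Theorem 3.3. Take a machine that, on an input of length $k=n$, marks off $\exp_2(n)$ cells, counts through all bit strings on them, and rejects. Apply Lemma 8.1(a) with $m=2^n+O(1)$. The resulting language $L$ has star height one and an expression of polynomial size. The computation $c$ has length $T\ge(J+2)\exp_3(n)$.

Let $x$ spell $c$ with its last symbol replaced by an accepting one. Take a height-one expression for $L$ of size $s$. As before, one of its chains contains the table with digits $x$ and with $W_N$ in every cell. Choose two cuts in each cell by Lemma 8.2, and let $y$ record the resulting axes.

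By Lemma 8.6, every tester blocks on $(x,y)$. So $y$ contains an accusation that passes all tests. Since $x$ violates (3) only at $T$, we have

$$y=0^{T-J-1}\,\pi\,!_i\qquad\text{with } i\equiv T\pmod{71}.$$

Suppose $T-J-1-k\ge71s$. Then among rows $k+1,\dots,T-J-1$, some 71 consecutive rows lie within one star. In the first cell of each of these rows, consider the first chosen cut. There are 70 combinations of phase and value, so two of the rows, $t<t'$, agree at this cut.

Delete the factor between these two cuts. The result is a table in the same chain. Its spliced cell is blank and retains the digit and both chosen cuts from row $t'$. So all cells are still free, and the new tracks are $x$ and $y$ with positions $t,\dots,t'-1$ removed.

The new digit track starts with $c_1\cdots c_k$, and its only halting symbol is the accepting one at the end. Since $1\le t'-t\le70$, the symbol $!_i$ now stands at the wrong position modulo 71. So there is no accusation, and every tester accepts. This contradicts Lemma 8.6.

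Therefore $s>(T-J-1-k)/71\ge\exp_3(n)$ for large $n$. For DFAs, let the machine count on $2^n$ cells, and use Lemma 8.1(b) with $m=n+O(1)$. ∎

## 9 Conclusion

We have determined the complexity of the star height problem for expressions, NFAs and DFAs, together with the worst-case size of expressions of minimal height. The full difficulty appears at height one, where an expression must choose which information about a long factor to discard.

## A Proofs for Sections 4 and 7

### A.1 Proof of Lemma 4.1

*From expressions to runs.* Let $E$ have height at most $h-j$. We show by induction on $E$ that there is a bound $B$ with the following property. For every $w\in L(E)$ and every state $(\bar P;R)$ of level $j$, there is a run on $w$ to some $(\bar P;R')$ with $R'\subseteq R\cdot L(E)$, which has cost at most $B$ and no priority above $o_j$.

The cases of $\emptyset$, $\varepsilon$, letters and unions are immediate. For a concatenation, add the bounds.

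For $E=E_0^*$, open with $P=R\cdot L(E)$. Read each factor from $L(E_0)$ by the induction hypothesis, and follow it by a repeat. This is allowed because $P\cdot L(E_0)\subseteq P$. Finally, close. Priority $o_j$ occurs twice, and a stretch with no priority above $o_{j+1}$ lies within the run on one factor. So the cost is at most the maximum of 2 and the bound for $E_0$.

Taking $j=0$ and $R=\{q_0\}$ proves the first statement.

*From runs to expressions.* Round $d$ up to a power of two. We define languages $E_j(R,R')$ for $j=h,\dots,0$. An *item* of level $j$ from $R$ to $R'$ is either

- a letter $a$ with $R\cdot a=R'$, or
- if $j<h$ and $R\subseteq R'$, a word of $\big(\bigcup_{R''\subseteq R'}E_{j+1}(R',R'')\big)^*$.

Let $E_j(R,R')$ consist of the concatenations of at most $d$ items that lead from $R$ to $R'$. By induction, $R\cdot w\subseteq R'$ for all $w\in E_j(R,R')$. So $E=\bigcup_{R\subseteq F}E_0(\{q_0\},R)$ is contained in $L$.

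Conversely, take a run of cost at most $d$ between states $(\bar P;R)$ and $(\bar P;R')$ of level $j$, with no priority above $o_j$. It splits into reads on level $j$ and excursions from an open to the matching close. Each piece contains priority $o_j$, so there are at most $d$ pieces.

The interior of an excursion splits at its repeats on level $j+1$ into runs with no priority above $o_{j+1}$. By descending induction, the excursion reads an item, and the whole run reads a word of $E_j(R,R')$. Hence $E=L$.

To write down $E_j$, describe sequences of at most $2^{i+1}$ items by a union, over the middle set, of products of two sequences of at most $2^i$ items. Each doubling multiplies the size by $2^{O(n)}$. So each level multiplies the size by $d^{O(n)}$, and each level $j<h$ adds one to the height. ∎

### A.2 Testing condition (2)

We merge the counters into one number, as in [1]. Put $\beta=d+1$. The *score* $s$ of a run starts at 0 and is updated by

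$$s\mapsto\beta^i(\lfloor s/\beta^i\rfloor+1)\ \text{ on priority }2i+1,\qquad s\mapsto\beta^i\lfloor s/\beta^i\rfloor\ \text{ on priority }2i .$$

Call a run *admissible* if its score stays below $\beta^{h+1}$.

In a run of cost at most $d$, digit $i$ of the score in base $\beta$ counts the priorities $2i+1$ since the last higher priority. No carry occurs, so the run is admissible.

Conversely, along a stretch with no priority above $2i+1$, the number $\lfloor s/\beta^i\rfloor$ never decreases, and it increases at each priority $2i+1$. So an admissible run has cost at most $\beta^{h+1}$. By (2) and Lemma 4.1, $\mathrm{sh}(L)\le h$ holds exactly when every word of $L$ has an admissible accepting run.

Both updates are monotone. We can therefore guess a counterexample letter by letter. We store the state of $\mathcal D$ and, for each state of $\mathcal A_h$, the least score of an admissible run reaching it. The $\varepsilon$-transitions are handled by iterating to a fixed point. This takes space $2^{O(n^2)}$, and Savitch's theorem removes the guessing. ∎

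## B Proof of Lemma 8.7

The upper bound is clear. For the lower bound, we use *cycle rank*. An acyclic graph has rank 0. A strongly connected graph with an edge has rank one more than the least rank obtained by deleting a vertex. The rank of any other graph is the largest rank of its strongly connected components. By Eggan's theorem [4], the star height of a language is the least rank of an NFA with $\varepsilon$-transitions that accepts it.

Take such an NFA for $(\mathtt lL\mathtt rL)^*$, of minimal rank $t\ge1$, in which every state lies on an accepting run. Call a state *left* if it is reached by a word whose last new letter is $\mathtt l$. This does not depend on the word: it holds exactly when the first new letter of every accepted continuation exists and is $\mathtt r$.

In each strongly connected component $C$ with an edge, choose a state $v_C$ whose deletion leaves rank at most $t-1$. If $v_C$ is not left, let $L_C$ be the set of words $u$ over the old alphabet such that $\mathtt lu\mathtt r$ labels a path in $C$. If $v_C$ is left, use $\mathtt ru\mathtt l$ instead.

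In both cases $L_C\subseteq L$, and the part of the path that reads $u$ avoids $v_C$. So $\mathrm{sh}(L_C)\le t-1$.

Suppose that for every $C$ there is a word $u_C\in L\setminus L_C$. Let $w$ be the concatenation of the words $\mathtt lu_C\mathtt ru_C$. For large $N$, an accepting run on $w^N$ reads a factor $ww$ inside one component $C$. This factor contains both $\mathtt lu_C\mathtt r$ and $\mathtt ru_C\mathtt l$, so $u_C\in L_C$, a contradiction.

Hence $L=L_C$ for some $C$, and $\mathrm{sh}(L)\le t-1$. ∎
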